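# Nonlinear Banach–Colmez spaces and the Jacobian criterion at $\ell=p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a smooth quasi-projective space over a relative Fargues–Fontaine curve. We prove that its space of sections is cohomologically smooth for $p$-torsion coefficients, in the sense of Mann, wherever the slopes of the tangent bundle are $>1$. This is the counterpart at $\ell=p$ of the Jacobian criterion of Fargues and Scholze, and the bound $1$ cannot be lowered. Under the same hypothesis, every morphism of diamonds between spaces of sections comes locally from a unique morphism over the curve. This extends Le Bras's full faithfulness theorem to nonlinear maps and nonlinear spaces.

**Résumé.** Nous démontrons un critère jacobien de lissité cohomologique en $\ell=p$ pour les espaces de sections sur la courbe de Fargues-Fontaine, lorsque les pentes du fibré tangent sont $>1$. Sous la même hypothèse, le foncteur des sections est pleinement fidèle sur les germes.

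**Contents.** 1. Introduction. 2. Spaces of sections and cohomological smoothness. 3. Some quotients of perfectoid polydiscs. 4. Local structure of spaces of sections. 5. The Jacobian criterion. 6. Morphisms of diamonds in terms of the curve. 7. Appendix: tubular neighbourhoods.

## 1. Introduction

Many of the moduli spaces used to geometrize the local Langlands correspondence are spaces of sections over the Fargues–Fontaine curve $X$. The linear ones are Banach–Colmez spaces [Col]. Le Bras [LB] identified their category with a heart $\mathrm{Coh}_X^-$ of the derived category of $X$. In particular, a vector bundle $\mathcal E$ with nonnegative slopes is determined by the sheaf of $\mathbf Q_p$-vector spaces $\mathcal{BC}(\mathcal E):S\mapsto H^0(X_S,\mathcal E)$. A relative version appears in [AL].

Fargues and Scholze [FS] replaced $\mathcal E$ by a smooth space $Z$ over the curve. Their Jacobian criterion says that, for $\ell\neq p$, the diamond $\mathcal M_Z$ of sections of $Z$ is $\ell$-cohomologically smooth at a section $s$ if $s^*T_Z$ has positive slopes. It is the basis of their local study of $\mathrm{Bun}_G$.

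Two questions arise about this nonlinear theory.

The first concerns $p$-adic coefficients. Mann [Man] constructed a six-functor formalism at $\ell=p$, on which the formalism of [ALM] for a $p$-adic version of [FS] is built. Smooth rigid varieties in characteristic $0$ are cohomologically smooth for it. The perfectoid disc $\mathcal{BC}(\mathcal O(1))$ is not, so the Jacobian criterion fails as stated. What should replace it?

The second is whether $\mathcal M_Z$ remembers $Z$ when no linear structure is available. Here too there is an obstacle. As Howe points out [How, §1.1], the spaces $\mathcal{BC}(\mathcal O(1/n))$ are all the same diamond, so a diamond need not even determine its tangent spaces.

We answer both questions under one hypothesis: the slopes of the tangent bundle are strictly greater than $1$.

### 1.1. Main results and plan of the article

Let $S$ be a perfectoid space of characteristic $p$, and let $X_S$ be its Fargues–Fontaine curve for the field $\mathbf Q_p$. Let $Z\to X_S$ be a smooth map of sousperfectoid adic spaces. Call it *quasi-projective* if, locally on $S$, it is Zariski closed in an open subset of some $\mathbf P^n_{X_S}$.

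**Definition 1.1.** The sheaf $\mathcal M_Z$ sends $S'\to S$ to the set of $X_S$-morphisms $s:X_{S'}\to Z$. We write $\mathcal M_Z^{>1}$ for the open subsheaf on which all slopes of $s^*T_{Z/X_S}$ are $>1$.

**Theorem 1.2.** *If $Z\to X_S$ is smooth and quasi-projective, then $\mathcal M_Z^{>1}\to S$ is $p$-cohomologically smooth. Where $s^*T_{Z/X_S}$ has degree $d$ and rank $h$, the dualizing complex is v-locally isomorphic to $\mathbf 1[2d-h]$.*

For $\ell\ne p$ the shift is $2d$. At $\ell=p$, duality sees the height of the tangent Banach–Colmez space as well as its dimension.

The bound is optimal: a Banach–Colmez space is $p$-cohomologically smooth if and only if it has no slope in $[0,1]$ (Corollary 5.1). The theorem also applies to parabolic reductions of $G$-bundles and to maps into quotient stacks (Corollaries 5.2 and 5.3).

**Remark 1.3.** Linear examples are discussed in [ALM, §4.4]. No novelty is claimed for negative slopes, for torsion sheaves, or for the failure of smoothness of perfectoid discs. We know of no earlier nonlinear criterion at $\ell=p$.

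For the second theorem, let $C$ be a complete algebraically closed nonarchimedean field of characteristic $p$, and put $X=X_C$. Write $(Z,s)$ for the germ of $Z$ along $s(X)$, and $(\mathcal M_Z,s)$ for the germ of $\mathcal M_Z$ at the point $s$.

**Theorem 1.4.** *Let $Z\to X$ be smooth and let $s\in\mathcal M_Z^{>1}(C)$.*

*(i) For every smooth $Z'\to X$ and every section $s'$ of $Z'$, the map*
$$\mathrm{Hom}_X\big((Z,s),(Z',s')\big)\longrightarrow \mathrm{Hom}_C\big((\mathcal M_Z,s),(\mathcal M_{Z'},s')\big)$$
*is bijective.*

*(ii) For every $i$,*
$$\varinjlim_{U\ni s}H^i_v(U,\mathbf Q_p)=\varinjlim_{W\supset s(X)}H^i(W,\mathcal O_Z),$$
*where $U$ and $W$ run through open neighbourhoods. These groups vanish for $i\geq2$.*

The morphisms on the right in (i) are arbitrary morphisms of v-sheaves. Thus every map out of $\mathcal M_Z^{>1}$ has a derivative. It also follows that $\mathcal M_Z$ is in general not locally isomorphic to its tangent Banach–Colmez space (Corollary 6.3).

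**Remark 1.5.** For smooth rigid varieties, a comparison between pro-étale cohomology and the coherent cohomology of a twistor stack is proved in [ALRS]. Theorem 1.4(ii) is a local statement of the same kind for $\mathcal M_Z$. Howe and Li [HL] use an implicit function theorem to give the $C$-points of some nonlinear spaces the structure of a Banach manifold. The parametrization needed here is an isomorphism of diamonds, with a Lipschitz estimate.

Both theorems come from a local model, constructed in Section 4. Near a section, $\mathcal M_Z^{>1}$ is étale locally the quotient of a perfectoid polydisc of dimension $d$ by $\mathbf Z_p^{d-h}$. The main point is that the group acts by power series *with integral exponents*, close to translations. The slope condition says that these translations lie in no $\mathbf Q_p$-rational hyperplane.

Section 3 studies such actions. The condition on the translations makes the fractional exponents almost acyclic, as in the classical computation for the torus (see [Sch13, §5] and [LB, §3.2]). The Cartier operator then produces an invariant volume form, and Poincaré duality follows. Section 5 passes from neighbourhoods of sections to all points. Section 6 lifts the computation to characteristic $0$ and proves Theorem 1.4.

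**Notation.** Perfectoid spaces have characteristic $p$, unless they are called untilts. They lie over an affinoid base with a fixed pseudo-uniformizer $\varpi$. Perfectoid algebras carry the spectral norm with $|\varpi|=1/p$, Tate algebras carry the Gauss norm, and $v=-\log_p|\cdot|$. Tuples carry the maximum norm, and $q^\chi=\prod q_i^{\chi_i}$. If $\gamma_1,\dots,\gamma_m$ are commuting operators on $W$, then $\mathrm{Kos}(W)$ is the Koszul complex of the $\gamma_j-1$, in degrees $0,\dots,m$, with differential $\delta$.

## 2. Spaces of sections and cohomological smoothness

In this section we fix norms, write a local equation for $\mathcal M_Z$, and recall what we use from [FS], [Man] and [HM].

### 2.1. Recollections on the curve

Let $S=\mathrm{Spa}(R,R^+)$ be affinoid perfectoid. On series $\sum_{n\gg-\infty}[b_n]p^n$ with $(b_n)$ bounded in $R$, put
$$\Big\|\sum[b_n]p^n\Big\|_r=\sup_n|b_n|^rp^{-n}\qquad(r>0).$$
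Then $\|\varphi(z)\|_r=\|z\|_{pr}$. Set $I=[1,p]$ and $J=\{1\}$. Let $\mathbb B_I(R)$ and $\mathbb B_J(R)$ be the completions for the supremum $\|\cdot\|$ of these norms over $I$ and over $J$. They are the rings of functions on affinoids $Y_{S,I}$ and $Y_{S,J}$.

The curve $X_S$ is obtained from $Y_{S,I}$ by identifying the two copies of $Y_{S,J}$ given by inclusion and by Frobenius. The cohomology of a bundle $\mathcal E$ is computed by $\varphi-1:\mathcal E(Y_{S,I})\to\mathcal E(Y_{S,J})$. For $\mathcal E=\mathcal O$ one gets an exact sequence of sheaves ([LB, §6.2], [FS, §II.2])
$$0\to\mathbf Q_p\to\mathbb B_I\xrightarrow{\varphi-1}\mathbb B_J\to0.\tag{2.1}$$
For $\mathcal O(1)$ the operator is $L=p^{-1}\varphi-1:\mathbb B_I\to\mathbb B_J$. The map $\ell(q)=\log[q]$ is an isomorphism from $1+R^{\circ\circ}$ onto $\ker L$ [FS, Prop. II.2.2]. If $q=\mathrm{AH}(y)$, where $\mathrm{AH}$ is the Artin–Hasse exponential, then
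$$\ell(q)=\sum_{n\in\mathbf Z}p^{-n}[y^{p^n}].\tag{2.2}$$

**Lemma 2.1.** *Put $\lambda(a)=\max_{n\in\mathbf Z}p^{\,n-ap^n}$ for $a>0$. This function is strictly decreasing, $\lambda(1/p)=1$, and $p^{-2}\le a\lambda(a)\le1$. In $\mathbb B_I(R)$ we have*
$$\|\ell(q)\|=\lambda(v(q-1)),\qquad \|[u]-[u']\|\le\min\Big(1,\frac1{v(u-u')}\Big)\quad(u,u'\in R^\circ).$$

*Proof.* The number $a\lambda(a)$ is the maximum of $tp^{-t}$ for $t\in ap^{\mathbf Z}$, and this set meets $[1/p,1]$. This gives the bounds on $\lambda$. The first formula follows from (2.2). Finally, $[u]-[u']=\sum_{k\ge0}[d_k]p^k$ vanishes in $W(R^\circ/(u-u'))$, so $v(d_k)\ge v(u-u')/p^k$. Its norm is therefore at most $\lambda(v(u-u'))$. ∎

### 2.2. The equation of a space of sections

**Theorem 2.2** ([FS, Th. IV.4.2]). *If $Z\to X_S$ is smooth and quasi-projective, then $\mathcal M_Z$ is a locally spatial diamond, compactifiable over $S$. The open locus of positive slopes is $\ell$-cohomologically smooth over $S$ for $\ell\ne p$.*

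From the last assertion we use only that $\mathcal M_Z^{>1}\to S$ is universally open [Sch17, Prop. 23.11].

Let $B$ be affinoid perfectoid, let $Z\to X_B$ be smooth with a section $s$, and put $T=s^*T_{Z/X_B}$. Write $\mathbf V(T)$ for the total space of $T$. A subscript $I$ or $J$ denotes pullback to $Y_{B,I}$ or $Y_{B,J}$.

**Lemma 2.3.** *There exist an open neighbourhood $W$ of $s(X_B)$, an open immersion $\psi:W_I\to\mathbf V(T)_I$ taking $s$ to $0$, and a convergent power series $Q$ from $\psi(W_J)$ to $\mathbf V(T)_J$ without terms of degree $\le1$, with the following property. The open subsheaf $\mathcal M_W\subset\mathcal M_Z$ is the sheaf of those $z\in T(Y_{S,I})$ that land in $\psi(W_I)$ and satisfy*
$$\varphi(z)-z=Q(z)\quad\text{on }Y_{S,J}.$$
*As $W$ shrinks, the $W_I$ and the $W_J$ form fundamental systems of neighbourhoods of the section.*

*Proof.* By Proposition 7.1, $X_B$ has a finite affinoid cover over whose members $Z$ is, near $s$, a vector bundle. Unions of small tubes in these charts give neighbourhoods $W$ with the last property, by quasi-compactness.

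The same proposition gives $\psi$ near $s(Y_{B,I})$, with derivative the identity. Its two pullbacks to $Y_{B,J}$ differ near zero by a map $z\mapsto z+Q(z)$. For $W$ small, a section of $W$ is a section of $W_I$ whose two pullbacks agree, and this is the stated equation. Finally, $\mathcal M_W$ is open because $|X_S|\to|S|$ is closed. ∎

### 2.3. Cohomological smoothness at $p$

For a small v-stack $M$ over the base, let $D(M)=\mathcal D^a_\square(\mathcal O_M^+/\varpi)$ be Mann's category of solid almost modules. Its unit is $\mathbf 1$, and all functors are derived.

The functors $f_!$ and $f^!$ are defined for *bdcs* maps, that is, maps which are $p$-bounded, locally compactifiable and representable in locally spatial diamonds. Such a map is *$p$-cohomologically smooth*, or *$p$-smooth* for short, if the following holds after every base change to a totally disconnected space: $f^!\mathbf 1$ is invertible, and $f^!\mathbf 1\otimes f^*\to f^!$ is an isomorphism. We use the following facts.

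**(a)** [Man, §§3.5–3.6] Bdcs maps are stable under composition and base change. They include separated étale maps and proper quasi-pro-étale maps. The property of being $p$-bounded is local on the source, is stable under composition, and holds for quasi-pro-étale maps.

**(b)** [Man, §§3.8, 3.10] Among bdcs maps, $p$-smoothness is stable under composition and base change, étale local on the source, and v-local on the target. For $p$-smooth $f$, the formation of $f^!\mathbf 1$ commutes with base change. Smooth maps of analytic adic spaces over $\mathbf Q_p$ are $p$-smooth. If $g$ is surjective and both $g$ and $fg$ are $p$-smooth, then so is $f$; this follows by applying the conservative functor $g^!$.

**(c)** [Man, §§3.1, 3.6] Let $P$ be affinoid perfectoid and of perfectly finite type over a totally disconnected space $B$. Then $D(P)$ is the category of solid almost $\mathcal O^+(P)/\varpi$-modules. The functors attached to $P\to B$ are those of [CS] for the corresponding map of discrete rings.

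**(d)** ([Man, §§3.4–3.5], [HM]) Let $V=\mathbf Z_p^m$ act on such a $P$ over $B$. Then $D(P/V)$ and $D(B/V)$ are the derived categories of smooth semilinear representations of $V$, and pushforward along $P/V\to B/V$ is the forgetful functor. The six functors extend to $\beta:B/V\to B$, with $\beta_!=\beta_*=\mathrm{Kos}$ and $\beta^!\simeq\beta^*[m]$.

We also call a v-stack over $S$ $p$-smooth if it has a $p$-smooth cover by diamonds that are $p$-smooth over $S$. The six functors extend to such stacks by [HM].

## 3. Some quotients of perfectoid polydiscs

Let $B=\mathrm{Spa}(A,A^+)$ be affinoid perfectoid and let $d\ge1$. Put
$$E_n=A^+\langle x_1^{1/p^n},\dots,x_d^{1/p^n}\rangle\quad(n\in\mathbf Z),\qquad E_\infty=\bigcup_nE_n,\qquad E=E_0[1/\varpi].$$
Let $P$ be the perfectoid polydisc with $\mathcal O^+(P)=\widehat{E}_\infty$. We use the multiplicative coordinates $q_i=1+\varpi x_i$. Let $V=\mathbf Z_p^m$, with basis $\gamma_1,\dots,\gamma_m$.

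**Definition 3.1.** A continuous action of $V$ on the $A^+$-algebra $E_0$ is *elliptic* if there are an integer $b\ge1$ and tuples $t_j=(t_{ij})_i\in(1+\varpi^2A^+)^d$ such that, with $c=2bdp$:

1. $\gamma_j(q_i)\in t_{ij}\,q_i\,(1+\varpi^{3c}E_0)$ for all $i,j$;
2. for every $\chi\in\mathbf Z^d\smallsetminus p\mathbf Z^d$, the ideal $(t_1^\chi-1,\dots,t_m^\chi-1)$ of $A^+$ contains $\varpi^b$.

Such an action extends to $P$ and is trivial on $E_0/\varpi$. The definition is stable under base change. The aim of this section is the following result.

**Theorem 3.2.** *For an elliptic action such that $f:P/V\to B$ is bdcs, the map $f$ is $p$-smooth. If $B$ is totally disconnected, then $f^!\mathbf 1\simeq\mathbf 1[d+m]$.*

The proof rests on two algebraic statements. Put $\bar E_n=E_n/\varpi$ for $n\le\infty$.

**Proposition 3.3.** *For every $A^+$-module $\Lambda'$ and every $n\ge0$, the cohomology of $\mathrm{Kos}(\Lambda'\otimes_{A^+}E_\infty/E_n)$ is killed by $\varpi^{2c/p^n}$.*

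**Proposition 3.4.** *There is a $V$-invariant $\bar E_0$-linear map $\mathrm{tr}:\bar E_\infty\to\bar E_0$ such that, for every $n\geq 0$, the map*
$$\bar E_n\to\mathrm{Hom}_{\bar E_0}(\bar E_n,\bar E_0),\qquad y\mapsto\mathrm{tr}(y\,\cdot),$$
*is $\varpi^{d/p^n}$ times an isomorphism of modules.*

### 3.1. Fractional exponents

For $k\ge1$, the $q^\chi$ with $\chi\in[0,p^k)^d$ form a basis of $E$ over its subring $E^{p^k}$. Since $x_i=(q_i-1)/\varpi$, the corresponding projections lower $v$ by at most $dp^k$. Put
$$\mathcal K=\bigoplus_{\chi\in[0,p)^d,\ \chi\ne0}E^pq^\chi .$$
Let $\gamma_j^0$ be the translation $q\mapsto t_jq$. It preserves $\mathcal K$. By condition 1, the operator $\gamma_j-\gamma_j^0$ on $E$ raises $v$ by at least $3c-1$.

**Lemma 3.5.** *Let $\gamma_1',\dots,\gamma_m'$ be commuting $A$-linear operators on $\mathcal K$ such that each $\gamma_j'-\gamma_j^0$ raises $v$ by at least $2c$. Their Koszul complex has an $A$-linear contracting homotopy $H$ that lowers $v$ by at most $c$.*

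*Proof.* Suppose first that $\gamma_j'=\gamma_j^0$. Choose $k$ with $b<p^k\le pb$. Then $\mathcal K$ is the sum of the stable subspaces $E^{p^k}q^\chi$, with $\chi\in[0,p^k)^d$ and $\chi\notin p\mathbf Z^d$.

For each such $\chi$, write $\varpi^b=\sum_j\alpha_j(t_j^\chi-1)$ with $\alpha_j\in A^+$. On $E^{p^k}$, the operator $\gamma_j^0-1$ raises $v$ by at least $p^k>b$. So on $E^{p^k}q^\chi$ the operator
$$\Theta=\sum_j\alpha_j(\gamma_j^0-1)$$
is $\varpi^b$ times an isometric automorphism. Contraction with $(\alpha_j)$ is a homotopy from $\Theta$ to $0$. Composing it with $\Theta^{-1}$ and summing over $\chi$ gives a contracting homotopy $H^0$. It lowers $v$ by at most $b+dp^k\le c$.

In general, let $\delta$ be the differential for the $\gamma_j'$. Then $U=\delta H^0+H^0\delta$ commutes with $\delta$, and $U-1$ raises $v$ by at least $c$. So $U$ is an isometric automorphism of the complex, and we take $H=U^{-1}H^0$. ∎

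*Proof of Proposition 3.3.* Identify $E/E^p$ with $\mathcal K$. The induced action of $V$ satisfies the hypothesis of the lemma, since $3c-1-dp\ge2c$.

The lattice $E_0/E_{-1}$ contains the elements of $\mathcal K$ with $v>0$, and all its elements have $v\ge-dp$. Hence $\varpi^{2c}H$ preserves it. So $\varpi^{2c}$ is $A^+$-linearly homotopic to zero on $\mathrm{Kos}(E_0/E_{-1})$.

Applying $\varphi^{-k}$, we see that $\varpi^{2c/p^k}$ is homotopic to zero on $\mathrm{Kos}(E_k/E_{k-1})$. The inclusions $E_{k-1}\subset E_k$ split over $A^+$, so they survive tensoring with $\Lambda'$. We conclude from $\sum_{k>n}p^{-k}\le p^{-n}$. ∎

### 3.2. An invariant volume form

Let $\omega_0=E_0\,dx_1\wedge\dots\wedge dx_d$. We abbreviate its generator to $dx$, and put $d\log q=\bigwedge_i dq_i/q_i$. The latter is $\varpi^d$ times a generator of $\omega_0$.

The Cartier operator $\mathcal C:\omega_0\to\omega_0$ is independent of coordinates, so it commutes with $V$. For $a\in[0,p)^d$, it sends $y^px^adx$ to $y\,dx$ if $a=(p-1,\dots,p-1)$, and to $0$ otherwise. After inverting $\varpi$, it sends $y^p\,d\log q$ to $y\,d\log q$, and its kernel is $\mathcal K\,d\log q$.

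**Lemma 3.6.** *There is a unit $u\in E_0$ such that $\Omega=u\,d\log q$ is fixed by $V$ and by $\mathcal C$.*

*Proof.* Identify $\omega_0[1/\varpi]$ with $E$ by means of $d\log q$. Then $\gamma_j$ acts by $y\mapsto J_j\gamma_j(y)$, where the Jacobian $J_j$ lies in $1+\varpi^{3c-1}E_0$. Lemma 3.5 applies to this action on $\ker\mathcal C=\mathcal K$ and gives a homotopy $H$.

Let $\sigma$ be the $p$-th power map, applied to each component of $\mathrm{Kos}(E)$. It is an additive section of $\mathcal C$, so $\delta\sigma-\sigma\delta$ takes values in $\mathrm{Kos}(\mathcal K)$. Put
$$F=\sigma-H(\delta\sigma-\sigma\delta).$$
From $\delta H+H\delta=1$ and $\delta^2=0$ we obtain
$$\delta F=F\delta,\qquad\mathcal CF=1,\qquad v(Fy)\ge p\,v(y)-c.$$
In particular $F^ny\to0$ whenever $v(y)>c$.

Now $v(\delta1)\ge3c-1$, and therefore $v(F1-1)\ge2c-1>c$. So $F^n1$ converges to an element $u$ with $v(u-1)>0$. We have $Fu=u$, hence $\mathcal Cu=u$. Also $\delta u=\lim F^n\delta1=0$. ∎

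*Proof of Proposition 3.4.* Put $\omega_n=E_n\,dx^{1/p^n}$. The map $\varphi^{-n}$ identifies $\omega_0$ with $\omega_n$. Under these identifications $\mathcal C$ becomes an equivariant $E_n$-linear map $\mathrm{Tr}:\omega_{n+1}\to\omega_n$.

The formula for $\mathcal C$ on monomials shows that $\mathrm{Tr}$ induces $\omega_{n+1}\simeq\mathrm{Hom}_{E_n}(E_{n+1},\omega_n)$. Hence $\mathrm{Tr}^n$ induces $\omega_n\simeq\mathrm{Hom}_{E_0}(E_n,\omega_0)$.

The forms $\Omega_n=\varphi^{-n}\Omega$ are invariant and satisfy $\mathrm{Tr}\,\Omega_{n+1}=\Omega_n$. Moreover $\Omega_n$ is $\varpi^{d/p^n}$ times a generator of $\omega_n$. For $y\in E_n$ put $\mathrm{tr}(y)=\mathrm{Tr}^n(y\Omega_n)/dx$, and reduce modulo $\varpi$. The result is invariant, because $dx$ is invariant modulo $\varpi$. ∎

### 3.3. Duality

*Proof of Theorem 3.2.* We may assume that $B$ is totally disconnected. Put $\Lambda=A^+/\varpi$, and consider
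$$P\xrightarrow{\ \pi\ }P/V\xrightarrow{\ \bar g\ }B/V\xrightarrow{\ \beta\ }B,\qquad f=\beta\bar g,\quad g=f\pi.$$

*Step 1: $f_*$ is conservative and preserves colimits.* The projection formula gives $f_*(\mathcal F\otimes\pi_*\mathbf 1)=g_*\pi^*\mathcal F$. By (c), this functor of $\mathcal F$ is conservative and preserves colimits.

The object $\pi_*\mathbf 1$ comes from the representation $C^0(V,\mathbf F_p)$. The Koszul complex of this representation resolves $\mathbf F_p$, so $f_*$ preserves colimits. The representation is also a union of successive extensions of $\mathbf F_p$. So $f_*\mathcal F=0$ implies $g_*\pi^*\mathcal F=0$, and then $\mathcal F=0$.

*Step 2: the trace.* Let $g_0:\mathrm{Spec}\,\bar E_0\to\mathrm{Spec}\,\Lambda$ be the structure map of affine $d$-space. By solid Serre duality [CS, Lectures VIII and XI], $g_{0!}\bar E_0=\mathcal H[-d]$. Here $\mathcal H$ is an $\bar E_0$-module in degree $0$, compact projective as a solid $\Lambda$-module. The residue $\mathrm{res}:\mathcal H\to\Lambda$ identifies $g_0^*N$ with
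$$N_0:=\underline{\mathrm{Hom}}_\Lambda(\mathcal H,N).$$

The ring $\bar E_\infty$ is integral and free over $\bar E_0$, and $V$ acts on it $\bar E_0$-linearly. Therefore
$$\bar g_!\mathbf 1=(\bar E_\infty\otimes_{\bar E_0}\mathcal H)[-d],$$
with $V$ acting on the first factor. The invariant map $\mathrm{res}\circ(\mathrm{tr}\otimes1)$ is a morphism $\bar g_!\mathbf 1\to\mathbf 1[-d]$. By the projection formula and (d), it defines a $D(B)$-linear transformation
$$\alpha:f^*[d+m]\longrightarrow\bar g^!\beta^!=f^!.$$
By Step 1, it suffices to show that $f_*\alpha(N)$ is an isomorphism for every $N\in D(B)$.

*Step 3: reduction to $N$ in degree $0$.* The complex $\mathrm{Kos}(\bar E_\infty/\bar E_n)$ consists of free $\bar E_0$-modules. By Proposition 3.3, it is killed by $\varpi^{2c(m+1)/p^n}$ in the derived category of $\bar E_0$. The same is then true of its tensor product with $\mathcal H$ or with $N_0$.

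Consider the restriction map
$$f_*f^!N=\underline{\mathrm{Hom}}\big(\mathrm{Kos}(\bar E_\infty)\otimes_{\bar E_0}\mathcal H,N\big)[d]\longrightarrow\mathrm{Kos}(\bar E_n)^\vee\otimes_{\bar E_0}N_0[d].$$
Its cone is killed by that power of $\varpi$, and its target preserves colimits in $N$. Letting $n\to\infty$, we find that $f_*f^!$ preserves colimits in the almost category. So does $f_*f^*$. We may therefore assume that $N$ is concentrated in degree $0$.

*Step 4: conclusion.* In $D(B/V)$ consider the maps
$$\bar E_n\otimes N_0\longrightarrow\bar E_\infty\otimes N_0\longrightarrow\underline{\mathrm{Hom}}(\bar E_\infty\otimes\mathcal H,\beta^*N)\longrightarrow\underline{\mathrm{Hom}}(\bar E_n\otimes\mathcal H,\beta^*N),$$
with tensor products over $\bar E_0$. The middle map is adjoint to the pairing
$$(y\otimes\nu,\ y'\otimes\eta)\mapsto\nu\big(\mathrm{tr}(yy')\eta\big).$$
Applying $\beta_*$ to it gives $f_*\alpha(N)$, up to shift.

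After applying $\beta_*$, the cones of the first and third maps are killed by $\varpi^{2c(m+1)/p^n}$, by Step 3.

An open subgroup of $V$ acts trivially on $\bar E_n$, and pullback along a $p$-smooth map commutes with internal Hom. So the last term is $\mathrm{Hom}_{\bar E_0}(\bar E_n,\bar E_0)\otimes N_0$, in degree $0$. By Proposition 3.4, the kernel and cokernel of the composite of the three maps are killed by $\varpi^{d/p^n}$.

It follows that the cohomology of the cone of $f_*\alpha(N)$ is killed by $\varpi^{c'/p^n}$, with $c'$ independent of $n$. The cone is therefore almost zero. ∎

## 4. Local structure of spaces of sections

We now show that the quotients of Section 3 are the local models of $\mathcal M_Z^{>1}$. We assume $h\ge1$; when $h=0$, Lemma 2.3 shows that a section is an open immersion into $\mathcal M_Z$.

**Theorem 4.1.** *Let $B=\mathrm{Spa}(A,A^+)$ be strictly totally disconnected and let $Z\to X_B$ be smooth. Let $s$ be a section such that $T=s^*T_{Z/X_B}$ has slopes $>1$, degree $d$ and rank $h$. Locally on $B$, there are a free elliptic action of $V=\mathbf Z_p^{d-h}$ on the polydisc $P$ of dimension $d$, and a separated étale map $P/V\to\mathcal M_Z$ through which $s$ factors.*

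### 4.1. A torsor over the space of sections

Put $m=d-h$. Apply [FS, Prop. II.3.1] to $T(-1)$, and use that semistable bundles of slope $0$ on $X_B$ are trivial [FS, Cor. II.2.20]. Locally on $B$, this gives an exact sequence
$$0\to\mathcal O^m\to\mathcal O(1)^d\xrightarrow{\ \mathrm{pr}\ }T\to0.\tag{4.1}$$
The first map is given by sections $\ell(t_1),\dots,\ell(t_m)$, with $t_j\in(1+A^{\circ\circ})^d$. Multiplying it by a power of $p$, we may assume $v(t_j-1)>2$.

These $t_j$ satisfy condition 2 of Definition 3.1 for some $b$. Indeed, let $\chi\in\mathbf Z_p^d$ be nonzero, and suppose that $t_j^\chi=1$ for all $j$ at a geometric point of $B$. Then $\chi:\mathcal O(1)^d\to\mathcal O(1)$ factors through $T$ at that point. This is impossible, because the slopes of $T$ are $>1$.

So $\max_j|t_j^\chi-1|$ is a continuous positive function on the product of $\mathbf Z_p^d\smallsetminus p\mathbf Z_p^d$ with the Berkovich spectrum of $A$. By compactness it is everywhere larger than some $|\varpi|^b$. Since open covers of $B$ split, condition 2 follows.

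Take $W$ and $Q$ as in Lemma 2.3, and a splitting $\sigma$ of (4.1) over $Y_{B,J}$. Put $\tilde Q=\sigma\circ Q\circ\mathrm{pr}$ and
$$\tilde{\mathcal M}=\{z\in\mathbb B_I^d:\ \mathrm{pr}(z)\in\mathcal M_W,\ Lz=\tilde Q(z)\}.$$
The lifts to $\mathbb B_I^d$ of a point of $\mathcal M_W$ form a torsor under $\mathbb B_I^m$. On this torsor, the equation defining $\tilde{\mathcal M}$ prescribes the value of $\varphi-1$. By (2.1), $\tilde{\mathcal M}\to\mathcal M_W$ is thus a torsor under $\mathbf Q_p^m$, acting by translations.

### 4.2. An isometric parametrization

For a perfectoid $A$-algebra $R$ put
$$\mathbf D(R)=\{q\in(1+R^{\circ\circ})^d:\ \|\ell(q)\|\le1\}=\{q:\ v(q-1)\ge1/p\}.$$
Write $q_i=\mathrm{AH}(\varpi^{1/p}\xi_i)$, with $\xi_i\in R^\circ$.

For $a\in\mathbf N[1/p]^d$, let $\mathrm{den}(a)$ be the common denominator of the $a_i$. Let $\mathcal L_I$ be the set of formal series
$$f=\sum_ab_a[\xi]^a,\qquad b_a\in\mathbb B_I(A),\quad b_a\to0,\qquad\|f\|_{\mathcal L}:=\sup_a\ \mathrm{den}(a)\|b_a\|<\infty.$$
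Define $\mathcal L_J$ in the same way. These are Banach algebras with submultiplicative norms. Restriction and $\varphi$ map $\mathcal L_I$ to $\mathcal L_J$, with norm $\le1$. Their elements can be evaluated on $\mathbf D(R)$, functorially in $R$. By (2.2), $\ell$ is an element of $\mathcal L_I^d$, with $\|\ell\|_{\mathcal L}\le1$ and $L\ell=0$.

**Lemma 4.2.** *For $f\in\mathcal L_I$ and $q,q'\in\mathbf D(R)$,*
$$\|f(q)-f(q')\|\le2p^2\,\|f\|_{\mathcal L}\,\|\ell(q)-\ell(q')\|.$$

*Proof.* Put $\mu=v(q-q')$. Then $v(\xi^a-\xi'^a)\ge(\mu-1/p)/\mathrm{den}(a)$. By Lemma 2.1,
$$\|[\xi]^a-[\xi']^a\|\le\mathrm{den}(a)\min\Big(1,\frac1{\mu-1/p}\Big)\le\frac{2\,\mathrm{den}(a)}\mu\le2p^2\,\mathrm{den}(a)\,\lambda(\mu).$$
Finally $\lambda(\mu)=\|\ell(q/q')\|$. ∎

**Lemma 4.3.** *For every $g\in\mathcal L_J$ there is $f\in\mathcal L_I$ with $Lf=g$ and $\|f\|_{\mathcal L}\le p\|g\|_{\mathcal L}$. The same holds for $L:\mathbb B_I(R)\to\mathbb B_J(R)$, with the norms $\|\cdot\|$, for every $R$.*

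*Proof.* Suppose first that $g=b[\xi]^a$, where $b=\sum_{n\gg-\infty}[b_n]p^n$ and $\|b\|_1\le1$. Split $b=b^++b^-$, where $b^+$ is the sum over $n<0$. Since $|b_n|\le p^n$,
$$\|b^+\|_r\le p^{1-r}\quad(r\ge1),\qquad\|b^-\|_r\le1\quad(r\le1).$$
Put
$$f=-\sum_{k\ge0}p^{-k}\varphi^k(b^+)[\xi]^{p^ka}+\sum_{k\ge1}p^k\varphi^{-k}(b^-)[\xi]^{a/p^k}.$$
In $\mathbb B_I(A)$, the coefficients of the two sums have norms at most $p^{k+1-p^k}$ and $p^{-k}$ respectively. So they tend to zero, and $Lf=g$ by telescoping. We have $\mathrm{den}(p^ka)\le\mathrm{den}(a)$ and $\mathrm{den}(a/p^k)\le p^k\mathrm{den}(a)$. Hence $\|f\|_{\mathcal L}\le\mathrm{den}(a)$, and all coefficients of $f$ have norm $\le1$.

Any $b\in\mathbb B_J(A)$ is a convergent sum of such Teichmüller series, each of norm at most $\|b\|$. Rescaling them by powers of $p$, we solve $Lf=b[\xi]^a$ with $\|f\|_{\mathcal L}\le p\,\mathrm{den}(a)\|b\|$ and with coefficients of norm $\le p\|b\|$. Summing over $a$ proves the first assertion. The second is the case of no variables, with $R$ in place of $A$. ∎

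We now rescale. Put $Q_N(z)=p^{-N}\tilde Q(p^Nz)$. As $\tilde Q$ has no terms of degree $\le1$, the Gauss norm $\varepsilon$ of $Q_N$ tends to $0$ when $N\to\infty$. Take $N$ so large that $\eta:=2p^3\varepsilon<1$, and that $\mathrm{pr}(p^Nz)$ lands in $\psi(W_I)$ whenever $\|z\|\le1$. Multiplication by $p^N$ then embeds
$$\mathcal N(R)=\{z\in\mathbb B_I(R)^d:\ \|z\|\le1,\ Lz=Q_N(z)\}$$
into $\tilde{\mathcal M}(R)$.

**Proposition 4.4.** *There is $\rho\in\mathcal L_I^d$ with $\|\rho\|_{\mathcal L}\le p\varepsilon$ such that $\iota=\ell+\rho$ is a bijection $\mathbf D(R)\to\mathcal N(R)$ for every $R$. It satisfies*
$$\|\rho(q)-\rho(q')\|\le\eta\,\|\ell(q/q')\|,\qquad\|\iota(q)-\iota(q')\|=\|\ell(q/q')\|.\tag{4.2}$$

*Proof.* We solve $L\rho=Q_N(\ell+\rho)$ by successive approximation, starting from $\rho=0$, whose error is at most $\varepsilon$. Lemma 4.3 removes an error of size $e$ with a correction of size $\le pe$. Since $Q_N$ is $\varepsilon$-Lipschitz on the unit ball, the new error is at most $p\varepsilon e$. The process converges and gives $\rho$. Lemma 4.2 gives (4.2), so $\iota$ is injective.

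Let $z\in\mathcal N(R)$ and $q\in\mathbf D(R)$, and put $u=z-\iota(q)$. Then $\|u\|\le1$ and $\|Lu\|\le\varepsilon\|u\|$. By Lemma 4.3 we can write $u=\ell(t)+u'$ with $\|u'\|\le p\varepsilon\|u\|$. Thus $t\in\mathbf D(R)$, and (4.2) gives
$$\|z-\iota(qt)\|\le\eta\|u\|.$$
Iterating from $q=1$ produces a sequence that converges in $\mathbf D(R)$ to a preimage of $z$. ∎

For $z\in\mathbb B_I(R)$, the pointwise norm of $z$ is continuous on the Berkovich spectrum of $R$, and its maximum is $\|z\|$. So the condition $\|z\|<1$ is open. On the polydisc $P$ we have $\|\ell(q)\|\le1/p$. Consequently $p^N\iota$ identifies $P$ with an open subsheaf
$$P_N\subset\tilde{\mathcal M}.$$
For $N$ large it contains the zero section, since $\|\ell(\iota^{-1}(0))\|\le p\varepsilon$.

### 4.3. The action has integral exponents

The next lemma follows an idea of Berger and Rozensztajn [BR], who recover $\mathbf F_p((x))$ inside its completed perfection by a Hölder condition.

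**Lemma 4.5.** *Let $f\in A\langle x^{1/p^\infty}\rangle$. Suppose that $|f(x)-f(x')|\le|x-x'|$ for all pairs of points of $P$ with values in a perfectoid field over $A$. Then $f\in A\langle x\rangle$.*

*Proof.* As $A$ is uniform, we may assume that it is a field. Fix $i$ and expand
$$f(x_1,\dots,x_i+u,\dots,x_d)-f(x)=\sum_{\mu>0}f_\mu(x)u^\mu.$$
Evaluating at the Gauss point with $|u|=r\le1$ gives $|f_\mu|r^\mu\le r$. Letting $r\to0$, we get $f_\mu=0$ for $\mu<1$.

For $k\ge1$, the coefficient of $u^{1/p^k}$ in $(x_i+u)^a$ is $a_kx_i^{a-1/p^k}$, where $a_k$ is the $k$-th digit of $a$ after the point, in base $p$. Distinct monomials of $f$ contribute distinct monomials to $f_{1/p^k}$. So all these digits vanish for every exponent of $x_i$ that occurs in $f$. ∎

*Proof of Theorem 4.1.* For $a\in V=\mathbf Z_p^m$ put $t_a=\prod_jt_j^{a_j}$. Translation by $\ell(t_a)$ preserves $\mathcal N$, and corresponds to the action of $p^Na$ on $\tilde{\mathcal M}$. Transport it to $\mathbf D$ by $\iota$, and write the result as
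$$\gamma_a(q)=t_a\,q\,e_a(q).$$
Then $\ell(e_a(q))=\rho(q)-\rho(\gamma_aq)$. The map $\gamma_a$ is an isometry for the distance $\|\ell(q/q')\|$, and it moves each point by $\|\ell(t_a)\|$. So (4.2) gives
$$\|\ell(e_a(q))\|\le\eta\|\ell(t_a)\|,\qquad\big\|\ell\big(e_a(q)/e_a(q')\big)\big\|\le\eta\|\ell(q/q')\|.$$

By Lemma 2.1, the first inequality gives $v(e_a-1)>3c$ for $N$ large. Here we use that $b$, and hence $c$, is independent of $N$. The second inequality gives $|e_a(q)-e_a(q')|\le|q-q'|$. By Lemma 4.5, the components of $e_a|_P$ therefore lie in $1+\varpi^{3c}E_0$.

Hence $V$ preserves $P$ and $E_0$. The action is continuous, because $v(e_a-1)\ge v(t_a-1)$, which tends to infinity as $a\to0$. It is therefore elliptic.

Finally, $P/V=P_N/p^NV$ is open in $\tilde{\mathcal M}/p^NV$. The latter is separated and étale over $\mathcal M_W$ [Sch17, Lemma 10.13]. ∎

## 5. The Jacobian criterion

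### 5.1. Proof of the theorem

Neighbourhoods of sections need not cover a diamond, so Theorems 3.2 and 4.1 do not yet give Theorem 1.2. We bridge the gap by comparing $\mathcal M_Z$ with a tube around it in a smooth ambient space.

*Proof of Theorem 1.2.* The question is local. We take $S$ affinoid and prove the theorem for small quasi-compact open subsets $M\subset\mathcal M_Z^{>1}$.

*Step 1: an embedding.* Through $Z\subset\mathbf P^n$, a point of $M$ gives a line bundle generated by sections $\sigma_0,\dots,\sigma_n$. We may assume that its degree $e$ is constant. Choose $2e+1$ untilts of $S$ that define disjoint divisors on $X_S$. For instance, take those given by $p=[\varpi^a]$ for distinct $a\in\mathbf Z[1/p]\cap[1,p)$.

Suppose that two points of $M$ agree on these divisors. Each $\sigma_i\sigma'_j-\sigma_j\sigma'_i$ is then a section of a line bundle of degree $2e$ that vanishes on a divisor of degree $2e+1$. It is zero, so the two points are equal.

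After shrinking $M$, evaluation thus gives an injection $i:M\to\mathbf A$, where $\mathbf A$ is a product over $S$ of affine spaces over untilts. By (b), $\mathbf A\to S$ is $p$-smooth. The injection $i$ is quasi-compact, hence quasi-pro-étale [Sch17, Cor. 10.6]. By (a) and Theorem 2.2, $M\to S$ is bdcs.

*Step 2: small balls are smooth.* Choose a surjection $s:B\to M$ with $B$ strictly totally disconnected. By Theorems 4.1 and 3.2, the corresponding section of $M\times_SB\to B$ has an open neighbourhood $U$ that is $p$-smooth over $B$.

Let $\mathbf A_k\subset\mathbf A$ be the closed polydisc of radius $|p|^k$. It is a quasi-compact open subgroup. Put
$$U_k=\{(y,b)\in M\times_SB:\ i(y)-i(s(b))\in\mathbf A_k\}.$$
These are quasi-compact open subsets, and their intersection is the section. By compactness of the constructible topology, $U_k\subset U$ for some $k$. Then $U_k\to B$ is $p$-smooth.

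*Step 3: conclusion.* Consider
$$\mu:M\times_S\mathbf A_k\to\mathbf A,\qquad(y,a)\mapsto i(y)+a.$$
The map $(\mathrm{pr}_1,\mu)$ identifies the source with an open subset of $M\times_S\mathbf A$. Hence $\mu$ is bdcs. Its image $\mathbf A'$ is open, because $M\to S$ is universally open.

The composite $B\times_S\mathbf A_k\to\mathbf A'$ is quasi-compact and surjective on points, so it is a v-cover. Since $\mathbf A_k$ is a subgroup, the pullback of $\mu$ along this cover is
$$U_k\times_S\mathbf A_k\to B\times_S\mathbf A_k.$$
This map is $p$-smooth. By (b), $\mu$ is $p$-smooth, and so $M\times_S\mathbf A_k\to S$ is $p$-smooth. The projection $M\times_S\mathbf A_k\to M$ is $p$-smooth and surjective. So $M\to S$ is $p$-smooth, again by (b).

The dualizing complex commutes with base change. By Theorem 3.2, its pullback along $s$ is $\mathbf 1[d+m]=\mathbf 1[2d-h]$. ∎

### 5.2. Banach–Colmez spaces and moduli of bundles

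Over $C$, the theorem of Le Bras and the classification of bundles show that every Banach–Colmez space has the form $\mathcal{BC}(\mathcal F)$, with
$$\mathcal F=\mathcal F_{<0}[1]\oplus\mathcal F_{[0,1]}\oplus\mathcal F_{>1}\oplus\mathcal F_{\rm tors}.$$
The first three terms are built from bundles with slopes in the indicated ranges.

**Corollary 5.1.** *The space $\mathcal{BC}(\mathcal F)$ is $p$-smooth if and only if $\mathcal F_{[0,1]}=0$.*

*Proof.* Theorem 1.2 applies to $\mathbf V(\mathcal F_{>1})$.

A torsion sheaf, or a negative bundle shifted by one, is the cone of a map $\mathcal O(a)^k\to\mathcal E$, where $a\ge2$ and $\mathcal E$ is a bundle with slopes $>1$. For a torsion sheaf, use sums of maps $\mathcal O(2)\to\mathcal O(2+n)$. For a negative bundle, embed it as a subbundle of some $\mathcal O(a)^k$ and let $\mathcal E$ be the quotient. In both cases $\mathcal{BC}(\mathcal E)$ is a torsor under $\mathcal{BC}(\mathcal O(a)^k)$ over the space in question, trivial over every affinoid perfectoid space. It is thus a $p$-smooth cover. This proves sufficiency.

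Conversely, if $\mathcal{BC}(\mathcal F)$ is $p$-smooth, then so is $\mathcal{BC}(\mathcal F_{[0,1]})$, by the above and (b). This space is the product of a perfectoid open polydisc of some dimension $e$ with some $\mathbf Q_p^k$ [LB, §2.3].

Suppose $(e,k)\ne(0,0)$. Let $g$ be the structure map of the product of a closed subpolydisc with $\mathbf Z_p^k$. As in §3.3, $g_!\mathbf 1$ is an infinite direct sum of copies of $\mathcal H[-e]$. So $g_*g^!=\underline{\mathrm{Hom}}(g_!\mathbf 1,-)$ has the functor $N\mapsto\prod_{\mathbf N}N[e]$ as a direct summand. This functor does not commute with direct sums, even almost. If $g$ were $p$-smooth, $g_*g^!$ would commute with them. ∎

**Corollary 5.2.** *Let $G$ be a reductive group over $\mathbf Q_p$ and $H\subset G$ a parabolic subgroup. The map $\mathrm{Bun}_H\to\mathrm{Bun}_G$ is $p$-smooth on the open locus where the bundle associated with $\mathrm{Lie}\,G/\mathrm{Lie}\,H$ has slopes $>1$.*

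*Proof.* Its fibre over a $G$-bundle $\mathcal E$ on $X_S$ is $\mathcal M_{\mathcal E/H}$. The associated bundle is the tangent bundle along the section. ∎

Now let $Z$ be a smooth quasi-projective variety over $\mathbf Q_p$ with an action of $\mathrm{GL}_n$. Let $\mathcal M_{[Z/\mathrm{GL}_n]}$ be the stack over $S$ of pairs $(\mathcal E,s)$, where $\mathcal E$ is a bundle of rank $n$ and $s$ is a section of the twist $Z_{\mathcal E}$.

**Corollary 5.3.** *The stack $\mathcal M_{[Z/\mathrm{GL}_n]}$ is $p$-smooth over $S$ on the locus where $\mathcal Q=\mathrm{coker}(\mathcal End\,\mathcal E\to s^*T_{Z_{\mathcal E}})$ has no nonzero map to $\mathcal O(1)$. In particular, taking $Z=\mathrm{GL}_n/G$, the stack $\mathrm{Bun}_G\times S$ is $p$-smooth over $S$.*

*Proof.* We reduce to spaces, as Hamann [Ham] does for $\ell\ne p$. Let $Z_{a,k}\to X_S$ classify a rank $n$ quotient $\mathcal O(-a)^k\to\mathcal E$ together with a point of $Z_{\mathcal E}$. It is a fibration with fibre $Z$ over a Grassmannian. It is smooth, and it is quasi-projective because $Z$ has a linearized ample line bundle.

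The fibres of $\mathcal M_{Z_{a,k}}\to\mathcal M_{[Z/\mathrm{GL}_n]}$ are open in $\mathcal{BC}(\mathcal E(a)^k)$. Restrict to the open locus where $\mathcal E(a)$ has slopes $>1$. There the map is $p$-smooth by Theorem 1.2, and it is open by Theorem 2.2. These charts cover the stack as $a$ and $k$ vary.

The tangent bundle $T$ of $Z_{a,k}$ along a section sits in an exact sequence $\mathcal E(a)^k\to T\to\mathcal Q\to0$. Hence $\mathrm{Hom}(T,\mathcal O(1))=\mathrm{Hom}(\mathcal Q,\mathcal O(1))$. So $T$ has slopes $>1$ exactly over the locus of the statement. That locus is therefore open, and Theorem 1.2 applies to its charts. ∎

Corollary 5.1 shows that no weaker condition on the tangent bundle alone, within the locus of positive slopes, implies $p$-smoothness. It leaves the following question open.

**Question 5.4.** Can $\mathcal M_Z$ be $p$-smooth near a section that has a slope in $(0,1]$ but is a limit of points of $\mathcal M_Z^{>1}$?

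## 6. Morphisms of diamonds in terms of the curve

We take $B=\mathrm{Spa}(C,\mathcal O_C)$ and $s\in\mathcal M_Z^{>1}(C)$. Let $K$ be either $I$ or $J$, and write $\mathcal O(Z_K,s)$ for the ring of germs of functions on $Z_K$ along the section. Pulling functions back along sections gives a map from this ring to the germs of sections of $\mathbb B_K$ on $\mathcal M_Z$.

**Proposition 6.1.** *The map $\mathcal O(Z_K,s)\to\varinjlim_{U\ni s}R\Gamma_v(U,\mathbb B_K)$ is a quasi-isomorphism.*

*Proof.* We keep the notation of Section 4.

*Step 1: passage to group cohomology.* By (4.2), the $P_N$ form a fundamental system of neighbourhoods of $0$ in $\tilde{\mathcal M}$. For $N'\gg N$, two points of $P_{N'}$ with the same image in $\mathcal M_Z$ differ by an element of $p^NV$. So the system $(P_N/p^NV)_N$ is pro-isomorphic to the system of open neighbourhoods of $s$.

The sheaf $\mathbb B_K$ is acyclic on affinoid perfectoid spaces ([LB, §8], [FS, §II.2]). So the cohomology of $P_N/p^NV$ is the continuous cohomology of $p^NV$ with values in $\mathbb B_K(P_N)$. It is computed by a Koszul complex [BMS, Lemma 7.3].

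*Step 2: decompletion.* Fix a large $N$, and identify $P_N$ with $P$ and $p^NV$ with $V$. Let $B^\circ$ be the unit ball of $\mathbb B_K(C)$, and put
$$\mathcal B=B^\circ\langle[x]^{1/p^\infty}\rangle.$$
This ring is stable under $V$, and $\mathcal B[1/p]=\mathbb B_K(P)$. The element $\theta=[\varpi^{1/p^2}]$ is a topologically nilpotent unit of $\mathbb B_K(C)$, and $\theta^p$ divides $p$ in $B^\circ$. Teichmüller lifts are additive modulo $p$, so there is an equivariant identification
$$\mathcal B/\theta=(B^\circ/\theta)\otimes_{\mathcal O_C}E_\infty.$$

Choose $n$, independently of $N$, with $2c/p^n<1/p^2$. For $N$ large, the components of $\rho/p^n$ and of $[e_a^{1/p^n}]-1$ lie in $p^2\mathcal B$. Define
$$w=[q^{1/p^n}]\exp(\rho/p^n),\qquad y=(w-1)/[\varpi^{1/p^n}].$$
The relation $\ell(e_a(q))=\rho(q)-\rho(\gamma_aq)$ gives
$$\gamma_a(w)=[t_a^{1/p^n}]\,w.$$
Moreover $y\equiv[x^{1/p^n}]\pmod\theta$.

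So $\mathcal A_N=B^\circ\langle y\rangle$ is a $V$-stable Tate algebra inside $\mathcal B$. The quotient $\mathcal B/\mathcal A_N$ is $\theta$-adically complete and $\theta$-torsion free, and its reduction is $(B^\circ/\theta)\otimes E_\infty/E_n$.

Put $\kappa=[\varpi^{2c/p^n}]$, and let $u$ be a cocycle of $\mathrm{Kos}(\mathcal B/\mathcal A_N)$. Proposition 3.3 lets us write $\kappa u=\delta u'+\theta u_1$, and $u_1$ is again a cocycle. Since $\theta/\kappa$ is topologically nilpotent, iteration shows that $\kappa u$ is a coboundary. Thus $\mathcal A_N[1/p]$ and $\mathbb B_K(P_N)$ have the same $p^NV$-cohomology.

*Step 3: passage to the limit.* The coordinate $z$ of $\tilde{\mathcal M}$ satisfies $z=p^{N+n}\log w$ on $P_N$. Conversely, $w=\exp(z/p^{N+n})$ on $P_{N'}$ for $N'\gg N$, because $w\equiv1\pmod{p^2}$ there.

Split (4.1) over $Y_{B,K}$ and write $z=(z',z'')$, with $z'\in\mathcal O^m$ and $z''\in T$. The bundle $T$ is free on $Y_{B,K}$, since $\mathbb B_K(C)$ is principal. Let $\mathcal T_N$ be the algebra of functions on the polydisc
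$$|z'|\le|p|^{N-2},\qquad|z''|\le|p|^N$$
over $Y_{B,K}$. The group $p^NV$ acts on it by translating $z'$. The two substitutions above identify the ind-systems $(\mathcal A_N[1/p])_N$ and $(\mathcal T_N)_N$. This identification respects the actions and the maps to $\mathbb B_K(P_N)$. It remains to compute $\varinjlim_NH^i(p^NV,\mathcal T_N)$.

The transition map from $N$ to $N+1$ factors through
$$H^i(p^{N+1}V,\mathcal T_N)\to H^i(p^{N+1}V,\mathcal T_{N+1}).$$
On both algebras, the Koszul operators are $\exp(p^{N+1}\partial_j)-1$, where $\partial_j=\partial/\partial z_j'$. Each is $p^{N+1}\partial_j$ times an invertible operator, given on both algebras by the same power series in $\partial_j$.

The displayed map is therefore the restriction map, from a polydisc to a strictly smaller one, on de Rham cohomology in the variables $z'$. It vanishes for $i>0$, by the Poincaré lemma. For $i=0$ we obtain the germs of functions of $z''$, that is, $\mathcal O(Z_K,s)$. ∎

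*Proof of Theorem 1.4.* (i) Apply Lemma 2.3 to $(Z',s')$, and let $T'$ and $Q'$ be the resulting data. A morphism of germs $(\mathcal M_Z,s)\to(\mathcal M_{Z'},s')$ is given by an element
$$z\in\varinjlim_UH^0(U,\mathbb B_I)\otimes_{\mathbb B_I(C)}T'(Y_{B,I})$$
that vanishes at $s$ and satisfies $\varphi(z)-z=Q'(z)$.

By Proposition 6.1 for $K=I$, the element $z$ comes from a unique germ of morphism $(Z_I,s)\to(Z'_I,s')$. By the same proposition for $K=J$, the equation says that the two pullbacks of this germ to $Y_{B,J}$ agree. By the last assertion of Lemma 2.3, it descends to a unique germ $(Z,s)\to(Z',s')$.

(ii) By (2.1) and Proposition 6.1, the left side is the cohomology of
$$\mathcal O(Z_I,s)\xrightarrow{\varphi-1}\mathcal O(Z_J,s).$$
The right side is the cohomology of the same complex. Indeed, $W$ is glued from $W_I$ along $W_J$, and affinoid tubes, on which $\mathcal O$ is acyclic, are cofinal among the neighbourhoods of the section in $Z_I$ and $Z_J$. ∎

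After base change to a geometric point, we obtain a differential calculus that depends only on diamonds.

**Corollary 6.2.** *Let $Z$ and $Z'$ be smooth over $X_S$, let $U\subset\mathcal M_Z^{>1}$ be open, and let $F:U\to\mathcal M_{Z'}$ be any morphism of v-sheaves over $S$. At every rank-one geometric point $s$ of $U$, the map $F$ has a derivative*
$$d_sF:s^*T_Z\to F(s)^*T_{Z'}.$$
*It is a map of vector bundles on the curve, and it satisfies the chain rule.* ∎

The germ of $\mathcal M_Z$ remembers more than the tangent bundle.

**Corollary 6.3.** *Let $Z=\mathbf P^1_X$, and let $s$ be the section given by a surjection $\mathcal O^2\to\mathcal O(1)$. Then $s^*T_Z=\mathcal O(2)$, but the germ $(\mathcal M_Z,s)$ is not isomorphic to $(\mathcal{BC}(\mathcal O(2)),0)$.*

*Proof.* By Theorem 1.4, such an isomorphism would give $(Z,s)\simeq(\mathbf V(\mathcal O(2)),0)$. After composing with a linear automorphism, its derivative is the identity.

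Local splittings of
$$0\to\mathcal O(-1)\to\mathcal O^2\to\mathcal O(1)\to0$$
give coordinates on $Z$ near $s$, with values in $\mathcal O(2)$. Changing a splitting by a section $u$ of $\mathcal O(-2)$ changes $z$ into $z/(1+uz)=z-uz^2+\cdots$. A linearization of the germ would make the cocycle of quadratic terms a coboundary. But its class in $H^1(X,\mathcal O(-2))$ is, up to sign, the class of the extension above, which does not split. ∎

## 7. Appendix: tubular neighbourhoods

The following statement is a relative form of Kiehl's tubular neighbourhood theorem.

**Proposition 7.1.** *Let $Y$ be an affinoid sousperfectoid space over $\mathbf Q_p$. Let $Z\to Y$ be smooth with a section $s$, and put $T=s^*T_{Z/Y}$. There is an isomorphism of germs $(Z,s)\simeq(\mathbf V(T),0)$ over $Y$ whose derivative is the identity.*

*Proof.* Locally on $Y$, a neighbourhood of $s$ is étale over a relative ball, with $s$ above the zero section. The zero section is the limit of the smaller balls, and étale maps and their sections spread out along this limit (see [FS, §IV.4.1]). So the statement holds locally on $Y$. By inversion of power series, it also follows that a morphism of germs with invertible derivative is an isomorphism.

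Suppose first that $T$ is free. Choose a finite rational cover $(Y_\alpha)$ and local isomorphisms $\psi_\alpha$. Write
$$g_{\alpha\beta}=\psi_\alpha\psi_\beta^{-1}=z+\sum_{k\ge2}g_{\alpha\beta,k}(z),$$
with $g_{\alpha\beta,k}$ homogeneous of degree $k$. The Čech complex of $\mathcal O_Y$ is exact in positive degrees. By the open mapping theorem, there is $D\ge1$ such that every $1$-cocycle is the coboundary of a cochain whose norm is at most $D$ times larger. After rescaling $z$, we have $\|g_{\alpha\beta,k}\|\le\varepsilon^{k-1}$ with $D\varepsilon<1$.

We construct series $u_\alpha=z+\sum_{k\ge2}u_{\alpha,k}$ with $u_\alpha\circ g_{\alpha\beta}=u_\beta$ and $\|u_{\alpha,k}\|\le(D\varepsilon)^{k-1}$. Suppose that they are constructed in degrees $<k$. The degree $k$ part of $u_\alpha\circ g_{\alpha\beta}-u_\beta$ is then a $1$-cocycle, of norm at most
$$\max_{1\le j<k}(D\varepsilon)^{j-1}\varepsilon^{k-j}\le D^{k-2}\varepsilon^{k-1}.$$
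Writing it as a coboundary gives the $u_{\alpha,k}$, with the required bound. The series $u_\alpha$ converge on the unit ball, and the $u_\alpha\circ\psi_\alpha$ glue to the desired isomorphism.

In general, choose $T'$ such that $T\oplus T'$ is free, and apply the above to $Z\times_Y\mathbf V(T')$. Restrict the isomorphism to $Z\times\{0\}$ and project to $\mathbf V(T)$. The resulting morphism of germs has derivative the identity, so it is an isomorphism. ∎
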